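\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Ad}{Ad}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\HH}{\mathbb H}
\newcommand{\A}{\mathbb A}
\newcommand{\V}{\mathbb V}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Zb}{\overline{\mathbb Z}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cY}{\mathcal Y}
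\newcommand{\cN}{\mathcal N}

\title{Height bounds for exceptional fibres\\ without degeneration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\V$ be a geometric variation of Hodge structures of odd weight and rank $\mu\ge10$ on a curve over $\Qb$, with Zariski dense symplectic monodromy. We bound the height of a point polynomially in its degree whenever the algebraic endomorphisms of its fibre span a space of dimension at least three and no summand of dimension greater than $\mu/2$ has only scalar endomorphisms. The bounds of Papas and Urbanik in higher weight require a strongly degenerate fibre. Ours requires no degenerate fibre, and the base may be complete.

Using a zero-free half-plane for Dedekind zeta functions, we also prove an endomorphism estimate in arbitrary odd weight and deduce finiteness statements of Zilber--Pink type.
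\end{abstract}

\section{Introduction}

\subsection{Motivation}

\subsubsection*{Atypical points of variations of Hodge structures}

Let $\V$ be a polarized variation of Hodge structures of odd weight and rank at least $6$ on a curve $S$, with monodromy dense in the symplectic group. A point whose fibre has a non-scalar endomorphism is atypical, and the conjecture of Baldi, Klingler and Ullmo \cite{BKU} predicts that there are finitely many such points. When $\V$ comes from a family over a number field $K$, the first step of the Pila--Zannier strategy is an inequality
\begin{equation}\label{eq:bound}
h(s)\le C_1[K(s):K]^{C_2}
\end{equation}
for the Weil height of these points.

\subsubsection*{Height bounds}

Andr\'e \cite[Ch.~X]{And} obtained the first such inequality, for abelian schemes with a completely multiplicative fibre. Papas \cite[\S1.1]{Pap22} asked whether \eqref{eq:bound} holds for the points with atypically large endomorphism algebra in any geometric variation over a curve.

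His main theorem proves \eqref{eq:bound} in odd weight, with symplectic Mumford--Tate group, under two further hypotheses. One is the Hodge conjecture for endomorphisms of the fibres. The other is the existence of a semistable fibre whose limit mixed Hodge structure satisfies $\dim W_0\ge2$. The bound then holds on a set $\Sigma$ defined by inequalities between $\dim W_0$ and the numerical invariants of the simple summands of the fibre.

The second hypothesis is restrictive. It excludes complete curves, and also all Lefschetz pencils of fibre dimension at least $3$. The purpose of this paper is to remove it.

\subsection{Our main result}

\textbf{The setting.} Let $K\subset\Qb\subset\C$ be a number field, $S$ a smooth geometrically irreducible curve over $K$, and $f:X\to S$ a smooth projective morphism of odd relative dimension $n$. Let $\V$ be $R^nf_*\Q$, or more generally its image under a self-adjoint projector induced by a relative algebraic correspondence. Write $\mu=2g$ for its rank. We assume throughout that \emph{the monodromy of $\V$ is Zariski dense in the symplectic group of the cup product}. By \cite{And92}, this holds if the monodromy is infinite and the generic special Mumford--Tate group is $\Sp_\mu$, as in \cite{Pap22}.

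For $s\in S(\Qb)$ let $D_s\subset\End(V_s)$ be the $\Q$-algebra of endomorphisms of the fibre $V_s$ induced by algebraic correspondences on $X_s$. Under the Hodge conjecture it is the algebra of all Hodge endomorphisms. We fix a Weil height $h\ge1$ on $S$.

\begin{definition}\label{def:B}
Let $\cB$ be the set of $s\in S(\Qb)$ such that
\begin{enumerate}
\item $\dim_\Q D_s\ge3$, and
\item no idempotent $\pi\in D_s$ of rank greater than $\mu/2$ satisfies $\pi D_s\pi=\Q\pi$.
\end{enumerate}
\end{definition}

For example, $s\in\cB$ if $D_s$ contains a number field of degree at least $3$, or a quaternion algebra, or a matrix algebra $M_m(\Q)$ with $m\ge2$, in each case with the same unit. The same holds if algebraic projectors split $V_s$ into three or more summands, each of dimension at most $\mu/2$.

\begin{theorem}\label{thm:main}
Assume $\mu\ge10$. There are constants $C_1,C_2$ such that
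\[
h(s)\le C_1[K(s):K]^{C_2}\qquad\text{for all }s\in\cB .
\]
\end{theorem}

The theorem is unconditional and assumes nothing about the boundary of $S$.

\begin{remark}
Theorem~\ref{thm:main} does not answer the question of \cite{Pap22} completely. It omits the points with $\dim D_s=2$, and those having a summand of dimension greater than $\mu/2$ with only scalar endomorphisms. For $\mu\ge10$ these are exactly the cases in which two conjugates of $D_s$ can never generate $\End(V_s)$. Some of these points belong to $\Sigma$ when a suitable degeneration exists, so neither theorem contains the other. Our constants depend on the choice of finitely many points of $\cB$.
\end{remark}

\subsection{Applications to finiteness}

To pass from \eqref{eq:bound} to finiteness one must find a small endomorphism. In weight one this is done by Masser and W\"ustholz \cite{MW}. We give a substitute in all odd weights for endomorphisms that are detected by eigenvalues of Galois elements. Fix a prime $\ell_0$.

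\begin{definition}
A point $s\in S(\Qb)$ is \emph{separated} if there are an idempotent $\pi\ne0,1$ in $D_s\otimes\Qb_{\ell_0}$ and an element of $\Gal(\Qb/K(s))$ which acts trivially on $D_s$ and has no common eigenvalue on the image and the kernel of $\pi$.
\end{definition}

This holds, for instance, if $D_s\ne\Q$ and the identity component of the $\ell_0$-adic monodromy group of $V_s$ contains an element with distinct eigenvalues. The next three results use the following statement.
\begin{itemize}
\item[(Z)] There is $\theta<1$ such that no Dedekind zeta function has a zero of real part greater than $\theta$.
\end{itemize}
It follows from the generalized Riemann hypothesis. A proof with $\theta=1-1/6000$, building on work of OpenAI, has been announced by Cureton and Thorner; see the account in \cite{FSW}. We have not checked that proof, and we keep (Z) as an explicit hypothesis.

\begin{theorem}\label{thm:end}
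Assume \textup{(Z)}. There is a constant $C$ such that, for each separated $s$, some non-scalar $t\in D_s$ preserves the integral lattice and satisfies
\[
\tr(tt^\dagger)\le C\bigl([K(s):K]\,h(s)\bigr)^C,
\]
where $\dagger$ is the adjoint for the cup product.
\end{theorem}

\begin{theorem}\label{thm:fin}
Assume \textup{(Z)} and $\mu\ge6$. Every set of separated points on which a bound \eqref{eq:bound} holds is finite. In particular, for $\mu\ge10$, the set $\cB$ contains only finitely many separated points.
\end{theorem}

Under the hypotheses of \cite{Pap22}, the theorem applies equally to the separated points of $\Sigma$. Sometimes separation is automatic. Say that $V_s$ is of \emph{$\mathrm{GL}_2$-type} if some self-adjoint element of $D_s$ has $g$ distinct eigenvalues. This includes the fibres with algebraic complex multiplication and those split by algebraic projectors into pieces of rank two.

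\begin{cor}\label{cor:gl2}
Assume \textup{(Z)}, that $\mu\ge10$, and that $\V$ has more than two non-zero Hodge numbers. Then only finitely many $s\in S(\Qb)$ have a fibre of $\mathrm{GL}_2$-type.
\end{cor}

\subsection{Related results}

Urbanik \cite{Urb} proved \eqref{eq:bound} in higher weight for fibres with a CM summand, given a degeneration with two independent vanishing cycles of a prescribed kind. Daw and Orr \cite{DO} treated all unlikely endomorphisms on Hodge generic curves in $\mathcal A_g$ with multiplicative degeneration. Cadoret and Tamagawa \cite{CT} need no degeneration and obtain finiteness in each bounded degree, but no bound of the form \eqref{eq:bound}.

In weight one, boundary hypotheses were recently removed for curves in $\mathcal A_2$ by OpenAI \cite{OAI} and for curves in $Y(1)^3$ by Papas \cite{Pap26}. We take three ideas from this work, as it is presented in \cite{Pap26}. The first is to use one exceptional point as a centre and to study the trace of the product of an endomorphism at $s$ with one at the centre; this goes back to \cite{DOP}. The second is to pair $s$ with a Frobenius conjugate. The third is to observe that Frobenius acts by signs when the resulting relation is trivial.

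The argument of \cite{Pap26} uses isogeny estimates to control the heights of the endomorphisms, and no such estimates are available for general points of $\cB$. We therefore replace G-functions by algebraic functions on covers of prime level $\ell$. An endomorphism then enters only through its reduction modulo $\ell$, and its size plays no role. The use of level covers is in the spirit of Bilu and Parent \cite{BP}. Our Diophantine tool is a uniform two-variable version of the method of Bombieri \cite{Bom}, with an argument modelled on the product theorem of Faltings \cite{Fal91}.

\subsection{Organization of the paper}

Sections~\ref{sec:setting} and~\ref{sec:hasse} fix notation and prove the Diophantine tool. Sections~\ref{sec:generic} and~\ref{sec:special} study the two ways in which our relations can become trivial. The relations are constructed in Section~\ref{sec:relations}, and Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}. Section~\ref{sec:app} contains the applications.

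\part{Background material}

\section{The setting and notational conventions}\label{sec:setting}

We put $d=\max(2,[K(s):K])$. The letter $C$ denotes constants which depend on the family and on fixed choices but not on $s$, and $c$ denotes absolute constants. Both may change from line to line.

\subsection{Places}

Let $\Omega$ be the set of places of $\Qb$, with the Galois invariant measure giving mass $1$ to the places above each place of $\Q$. Thus $h(\xi)=\int_\Omega\log^+|\xi|_v$ for $\xi\in\Qb^k$, where $|\cdot|_v$ is the maximum norm. The height of a polynomial is the projective height of its coefficients.

A \emph{system of radii} is a function $v\mapsto r_v\in(0,1]$ which factors through the places of a number field and equals $1$ above almost all primes. Its \emph{cost} is $\int\log(1/r_v)$. We often use the following observation: discarding the places with $|\xi|_v\ge r_v$ decreases an integral of $\log^+(1/|\xi|_v)$ by at most the cost.

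\subsection{Endomorphisms and conjugation}

Let $T_s\subset V_s$ be the integral lattice. Since $\V$ is irreducible, the cup product is a polarization up to sign. Hence $\dagger$ is a positive involution of $D_s$. We write $\End^+$ for the self-adjoint endomorphisms of trace zero and $\End^-$ for the skew-adjoint ones. These are non-trivial absolutely irreducible representations of $\Sp_\mu$ on which the trace form is non-degenerate, and the same is true modulo large primes. We have $D_s=\Q\oplus D_s^+\oplus D_s^-$ with $D_s^\pm=D_s\cap\End^\pm$.

An element $\tau\in\Gal(\Qb/\Q)$ carries our family to one of its finitely many conjugates, which satisfy the same hypotheses. Through \'etale cohomology it induces isomorphisms
\[
\tau:T_s\otimes\Z_\ell\to T_{\tau s}\otimes\Z_\ell .
\]
These are similitudes with multiplier $\chi_\ell(\tau)^{-n}$, where $\chi_\ell$ is the cyclotomic character. Conjugating cycles gives an isomorphism $t\mapsto t^\tau$ from $D_s$ to $D_{\tau s}$, with $t^\tau=\tau t\tau^{-1}$ for every $\ell$. It preserves integrality, traces and $\dagger$.

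The group $\Gal(\Qb/K(s))$ acts on $D_s$ through a finite group, whose order is bounded in terms of $\mu$ by Minkowski's theorem. Let $L$ be the fixed field of the kernel. Then $[L:\Q]\le Cd$.

We use the theorem of Katz and Messing \cite[Thm.~2]{KM}: on a smooth projective variety over $\overline\F_p$, the trace of an algebraic self-correspondence on $H^n(-,\Q_\ell)$ is rational and independent of $\ell\ne p$. We also use strong approximation \cite{MVW}: for large $\ell$, the monodromy of $\V$ modulo $\ell$ is all of $\Sp_\mu(\F_\ell)$.

\subsection{Charts}\label{sec:charts}

Cover $S(\C)$ by finitely many simply connected semialgebraic open sets, each a small disc or a sector at a boundary point, and fix a flat integral frame on each. We call these sets \emph{charts}. There are finitely many transition matrices. On a chart, the period map to the compact dual is definable in $\R_{\mathrm{an},\exp}$. The Hodge norm and the norm given by the frame differ by a bounded factor on a disc, and by at most a power of $\log(1/|z|)$ on a sector with coordinate $z$. See \cite{Sch,BKT}. We make the same choices for the conjugate families.

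\section{A Hasse principle for algebraic functions}\label{sec:hasse}

Let $u:\cY\to\A^k$ be a finite morphism over $\Qb$. A \emph{sheet} at $a\in\A^k(\Qb)$ is a formal section of $u$ at $a$. It \emph{has radii} $(r_v)$ if, for every $v$, it converges on the open $v$-adic polydisc of radius $r_v$ about $a$.

We need two known estimates. The first is due to Dwork and Robba \cite[Thm.~3.1]{DR}; see also \cite{DvdP}.

\begin{lemma}\label{lem:DR}
Let $k=1$, let $u$ have degree $m$, and suppose $u$ is \'etale above the open $v$-adic disc of radius $r$ about $a$. If $v$ is archimedean or lies above a prime $p>m$, every sheet at $a$ converges on this disc. If $v$ lies above $p\le m$, every sheet converges on the open disc of radius $r/(mp^{1/(p-1)})$.
\end{lemma}

\begin{lemma}\label{lem:Eis}
Let $R\in\Qb[z,w]$ be irreducible, of degree at most $\delta\ge2$ and height at most $\eta$. Suppose that $y=au^\kappa(1+b_1u+b_2u^2+\cdots)$, with $a\neq0$ and $\kappa\in\Z$, satisfies $R(u^e,y)=0$ for some $1\le e\le\delta$. Then $h(a)\le\delta^c(\eta+1)$. Moreover there is a system of radii of cost at most $\delta^c(\eta+1)$ on which $\sum b_ju^j$ converges with absolute value less than $1$, and less than $1/2$ at archimedean places.
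\end{lemma}

\begin{proof}
The explicit Eisenstein theorem \cite[Thm.~6.3]{BB} gives $A_v\ge1$ with $\int\log A_v\le\delta^c(\eta+1)$ such that $|a|_v\le A_v$ and $|ab_j|_v\le A_v^{j+1}$. Take $r_v=\min(1,|a|_v)/A_v^2$, divided by $3$ at archimedean places.
\end{proof}

The next result takes the place of the principle of global relations for G-functions.

\begin{prop}\label{prop:hasse}
Let $k\in\{1,2\}$, let $\cY$ be an integral variety, and let $u:\cY\to\A^k$ be finite and surjective of degree $m$. Let $u$ be \'etale at $P\in\cY(\Qb)$, with $\xi=u(P)\ne0$. Let $\mathcal C$ be a set of sheets at $0$ with radii $(r_v)$. Let $\Omega'$ be the set of $v$ such that $|\xi|_v<r_v$ and $P$ is the $v$-adic value at $\xi$ of a sheet in $\mathcal C$. Suppose that $1/\Theta\le\varepsilon\le1/4$ and that
\begin{enumerate}
\item $m\le\Theta$ and $|\mathcal C|\le\varepsilon^km$;
\item $(r_v)$ has cost at most $\Theta$;
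\item the sheet through $P$ has radii $(\rho_v)$ of cost at most $\Theta(h(\xi)+1)$.
\end{enumerate}
Then either
\begin{equation}\label{eq:hasse}
\int_{\Omega'}\log(1/|\xi|_v)\le c\,\varepsilon\,h(\xi)+c\,\Theta,
\end{equation}
or $\xi$ is a zero of a non-zero polynomial of degree and height at most $\Theta^c$. For $k=1$ the second alternative gives $h(\xi)\le\Theta^c$.
\end{prop}

\begin{proof}
Choose regular functions $f_1,\dots,f_m$ on $\cY$ which are linearly independent over $\Qb(u)$ and integral over $\Zb[u]$. There is an exponent $a$ such that $|f_j|_v\le\max(1,|u|_v)^a$ at all $v$-adic points of $\cY$ when $v$ is finite. The same holds up to a constant factor when $v$ is archimedean.

Let $M$ be a large integer and $N=\lfloor M/(2\varepsilon)\rfloor\ge2M$. Terms $o(M)$ refer to $M\to\infty$ and may depend on all the data. For this reason no bound on the $f_j$ is needed.

\emph{The auxiliary function.} We look for $F=\sum A_j(u)f_j\ne0$, with the $A_j$ of degree less than $M$ in each variable, which vanishes to order at least $N$ on each sheet in $\mathcal C$. There are $mM^k$ unknowns and at most $|\mathcal C|N^k\le mM^k/2$ equations. By Cauchy's inequalities each equation has height at most $N\Theta+o(M)$. The coefficients lie in a number field independent of $M$. Siegel's lemma \cite[\S2.9]{BG} gives a solution whose vector $A$ of coefficients satisfies
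\[
h(A)=\int\log|A|_v\le N\Theta+o(M).
\]
Let $\nu$ be the order of $F$ at $P$, and let $\beta\ne0$ be a Taylor coefficient of order $\nu$ of $F$ in the coordinates $u-\xi$.

\emph{First case: $\nu\le M/\Theta$ for infinitely many $M$.} Cauchy's inequalities on the sheet through $P$ give, for all $v$,
\[
|\beta|_v\le|A|_v\max(1,|\xi|_v)^{kM+a}\rho_v^{-\nu}.
\]
For $v\in\Omega'$ we may instead compute $\beta$ on a sheet in $\mathcal C$. On that sheet the coefficients of $F$ of degree $j$ vanish for $j<N$, and are at most $|A|_vr_v^{-j}$ for all $j$. Therefore
\[
|\beta|_v\le|A|_v\,r_v^{-\nu}\,(|\xi|_v/r_v)^{N-\nu}.
\]
At archimedean places both inequalities hold up to a factor $c^N$, and we use the second only when $|\xi|_v\le r_v/4$. Put $\Lambda=\int_{\Omega'}\log(r_v/|\xi|_v)$. The product formula gives
\[
(N-\nu)(\Lambda-\log4)\le N\Theta+kMh(\xi)+\nu\Theta(h(\xi)+2)+cN+o(M).
\]
Dividing by $N$ and letting $M\to\infty$ yields \eqref{eq:hasse}.

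\emph{Second case: $\nu>M/\Theta$ for all large $M$.} The norm $R\in\Qb[u]$ of $F$ is non-zero because $\cY$ is integral. Its value at a general point is the product of the values of $F$ on the fibre. Hence $R$ vanishes to order at least $\nu$ at $\xi$, has degree at most $m(kM+a)$, and has height at most $mh(A)+o(M)$. So its degree and height are at most $\delta=c\Theta^3M$, and $\delta/\nu\le c\Theta^4$.

We use Gelfond's inequality \cite[Thm.~1.6.13]{BG}: in any factorization of $R$, the sum of the heights of the factors is at most $h(R)+k\deg R$. Remove the irreducible factors that do not vanish at $\xi$. If a remaining factor has exponent at least $\nu/2$, its degree and height are at most $c\Theta^4$ and we are done. This always happens when $k=1$.

Otherwise each irreducible factor of $R$ fails to divide some divided derivative of $R$ of order less than $\nu/2$. There are at most $\delta$ factors. So some combination $R_1$ of these derivatives, with integer coefficients between $0$ and $\delta$, is coprime to $R$. It has height at most $c\delta$ and order at least $\nu/2$ at $\xi$. The resultant of $R$ and $R_1$ with respect to $u_2$ is non-zero, has degree and height at most $c\delta^2$, and vanishes to order at least $\nu^2/2$ at $\xi_1$. Gelfond's inequality gives $h(\xi_1)\le c\Theta^8$, and we take the polynomial $u_1-\xi_1$.
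\end{proof}

\part{The trivial relations}

\section{Pairs of algebras in general position}\label{sec:generic}

Since $n$ is odd, the Weil operator composed with complex conjugation is a quaternionic structure on $V_s\otimes\C$. Its commutant is a real form $M_g(\HH)$ of $\End(V_s\otimes\C)$, on which $\dagger$ is the conjugate transpose. This real form contains $A=D_s\otimes\R$.

Let $U\subset M_g(\HH)$ be the unitary group, a compact form of $\Sp_\mu(\C)$. A $\dagger$-stable subalgebra $A$ is determined up to $U$-conjugacy by its isomorphism class and the multiplicities of the simple $A\otimes_\R\HH^{\mathrm{op}}$-modules in $\HH^g$. There are therefore finitely many conjugacy classes. We call the class of $A$ the \emph{type} of $s$.

A \emph{sign automorphism} is an algebra automorphism which acts on $A^+$ by one sign and on $A^-$ by one sign. It preserves every $\dagger$-stable subalgebra.

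\begin{definition}
Let $s$ and $s_0$ have the same type. An isometry $\gamma:V_s\to V_{s_0}$, over a field of characteristic zero, is \emph{generic} if
\begin{enumerate}
\item $\gamma D_s\gamma^{-1}$ and $D_{s_0}$ generate the full endomorphism algebra, and
\item for each non-trivial sign automorphism $\alpha$, taken with the same signs on both algebras, no non-zero endomorphism $\Phi$ satisfies $\Phi a=\alpha(a)\Phi$ for all $a$ in each of the two algebras.
\end{enumerate}
\end{definition}

\begin{prop}\label{prop:generic}
Let $g\ge5$ and let $s,s_0\in\cB$ have the same type. The non-generic isometries are zeros of a polynomial with rational coefficients, of degree bounded in terms of $g$, which does not vanish on all isometries.
\end{prop}

\begin{proof}
Both conditions say that certain matrices of bounded size have full rank, and the entries are polynomials of bounded degree in $\gamma$. It suffices to find one generic isometry over $\C$. Identify $D_s\otimes\R$ and $D_{s_0}\otimes\R$ with the same $A\subset M_g(\HH)$.

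\emph{Step 1: four subalgebras.} We claim that $A$ contains a $\dagger$-stable subalgebra $A_0$ of one of the following forms.
\begin{itemize}
\item[(a)] $\R^3$ acting on $\HH^{g_1}\oplus\HH^{g_2}\oplus\HH^{g_3}$, with $g/2\ge g_1\ge g_2\ge g_3\ge1$.
\item[(b)] $\C\times\R$ acting on $\HH^{g_1}\oplus\HH^{g_2}$, with $g_1\ge g_2\ge1$.
\item[(c)] $\HH$, embedded as scalar matrices.
\item[(d)] $1\otimes M_2(\R)$ acting on $\HH^{g/2}\otimes\R^2$.
\end{itemize}
Write $1=\pi_1+\dots+\pi_k$ with orthogonal primitive self-adjoint idempotents of $A$, of quaternionic ranks $g_1\ge\dots\ge g_k$. Each $\pi_iA\pi_i$ is $\R$, $\C$ or $\HH$. If $k=1$, then $A=\HH$ because $\dim A\ge3$.

Suppose $k\ge2$ and $g_1>g/2$. If $\pi_1A\pi_1=\R$, then for reasons of rank $\pi_1$ is a primitive central idempotent of $D_s\otimes\C$ equal to all its Galois conjugates. This contradicts Definition~\ref{def:B}(2). So $\pi_1A\pi_1$ contains $\C$ and we obtain (b).

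Suppose $g_1\le g/2$. If $k=2$, either some $\pi_iA\pi_i$ contains $\C$, giving (b), or $A=M_2(\R)$, giving (d). If $k\ge3$, we merge the two smallest idempotents repeatedly until three remain, and obtain (a).

\emph{Step 2: reduction to a stabilizer.} Let $\cN\subset U$ be the compact group of elements acting on $A_0$ by sign automorphisms, and let $\mathfrak n$ be its Lie algebra. In Step 3 we find $Z\in\mathfrak n^\perp\subset\operatorname{Lie}U$ whose stabilizer in $\cN$ is $\{\pm1\}$. The exponential map from $\mathfrak n^\perp$ to $U/\cN$ is $\cN$-equivariant and injective near $0$. Hence $\cN\cap\gamma\cN\gamma^{-1}=\{\pm1\}$ for $\gamma=\exp(rZ)$ with $r>0$ small.

The joint commutant of $A$ and $\gamma A\gamma^{-1}$ is then a $\dagger$-stable algebra with unitary group $\{\pm1\}$, so it is $\R$. The double commutant theorem gives condition (1). If $\Phi\in M_g(\HH)$ is a non-zero solution of the equations in (2), then $\Phi^\dagger\Phi$ lies in this commutant. So a real multiple of $\Phi$ lies in $\cN\cap\gamma\cN\gamma^{-1}$, which forces $\alpha$ to be trivial. The equations are linear, so there is no non-zero complex solution either.

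\emph{Step 3: the choice of $Z$.} Below, $i,j,k$ are the quaternion units and $\Lambda$ is a real diagonal matrix with distinct positive entries.

(a) The only sign automorphism is the identity, since some element of $A_0^+$ has non-scalar square. So $\cN$ consists of the block diagonal matrices $(u_1,u_2,u_3)$, and $Z$ is given by blocks $Z_{12},Z_{13},Z_{23}$. If $(u_1,u_2,u_3)$ fixes $Z$, then $u_2$ commutes with $Z_{12}^\dagger Z_{12}$ and $Z_{12}^\dagger Z_{13}Z_{23}^\dagger$. We can arrange that the first matrix is $\Lambda$ and that all rows of the second equal $(i,j,1,\dots,1)$. Here we use $g_2\ge2$, which follows from $g\ge5$. The joint commutant of these two matrices is $\R$, and so the same holds for general $Z$. For general $Z$ also $Z_{23}$ is injective and $(Z_{12}\ Z_{13})$ is surjective. Thus $u_2=\pm1$, and $u_3$ and $u_1$ equal the same sign.

(b) Take $Z=\left(\begin{smallmatrix}\Lambda j&W\\-W^\dagger&0\end{smallmatrix}\right)$ with $W$ general. Then $W$ is injective, and each off-diagonal entry $y$ of $WW^\dagger$ satisfies $jyj^{-1}\ne\pm y$. Such entries exist because $g_1\ge3$. For $(u_1,u_2)\in\cN$, the entries of $u_1$ lie all in $\C$ or all in $\C j$. If this element fixes $Z$, then $u_1$ is diagonal with entries all in $\{\pm1\}$ or all in $\{\pm j\}$. It also commutes with $WW^\dagger$, so $u_1=\pm1$. Then $u_2$ is the same sign.

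(c) Here $\cN=O(g)$. Take $Z=\Lambda i+Wj$, where all entries of $W$ are $1$.

(d) Let $E_1,E_2$ be a basis of the symmetric $2\times2$ matrices of trace zero, and let $J$ be the rotation by a right angle. Then $\cN$ consists of the elements $u\otimes1$ and $u\otimes J$. Take
\[
Z=W\otimes E_1+j\otimes E_2+\Lambda\otimes J,
\]
where $W$ is skew-Hermitian with entries $i$ on the diagonal and $1+i$ above it. An element fixing $Z$ has $u$ diagonal. For $u\otimes1$, the entries commute with $i$ and $j$, so they are signs, and $W$ forces them to be equal. For $u\otimes J$, the entries anticommute with $i$ and $j$, so they are $\pm k$. This is impossible because $k(1+i)k^{-1}\ne\pm(1+i)$.
\end{proof}

We pass from algebraic conditions to congruence conditions as follows.

\begin{lemma}\label{lem:density}
Let $\phi$ be a polynomial of degree at most $\delta$ over $\F_\ell$ which is not identically zero on the variety $\Sp_\mu$. Its zeros have density at most $C(\mu,\delta)/\ell$ in $\Sp_\mu(\F_\ell)$. If instead $\phi$ has coefficients in $\Q_\ell$, the same holds for the reductions of its zeros in $\Sp_\mu(\Z_\ell)$.
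\end{lemma}

\begin{proof}
The first assertion is the standard upper bound for the number of points on a hypersurface of bounded degree in the geometrically integral variety $\Sp_\mu$. For the second, consider the elements of $\Z[\Sp_\mu]$ which have degree at most $\delta$ over $\Q$. They form a finitely generated saturated submodule. After scaling, $\phi$ is a $\Z_\ell$-combination of a fixed basis of this module, with at least one unit coefficient. Its reduction is non-zero and of bounded degree.
\end{proof}

\section{Curves on which two families agree}\label{sec:special}

Let $(S',\V')$ be a conjugate of $(S,\V)$. An irreducible curve $\Gamma\subset S\times S'$ dominating both factors is called \emph{special} if the local systems $\End^-\V$ and $\End^-\V'$ become isomorphic on its normalization $\widetilde\Gamma$.

In that case Goursat's lemma shows that the algebraic monodromy group, in the product of the two adjoint groups, is the graph of an isomorphism over $\Q$. So at each $y\in\widetilde\Gamma$ there is a similitude $\iota_y$ from the fibre of $\V$ to the fibre of $\V'$, unique up to $\Q^\times$, such that $\Ad\iota_y$ defines an isomorphism of local systems $\End\V\to\End\V'$.

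The map $\iota_y$ respects the Hodge structures. Indeed, the flat maps $\End^-\V\to\End^-\V'$ form a line, which has type $(0,0)$ by the theorem of the fixed part. Hence $\Ad\iota_y$ matches the elements of $\End^-\otimes\C$ that define the two Hodge gradings.

\begin{lemma}\label{lem:finite}
There are finitely many special curves.
\end{lemma}

\begin{proof}
Identify the two compact duals. Fix a chart on each curve, with period maps $\Pi$ and $\Pi'$. Both are non-constant. For $\gamma\in\Sp_\mu(\C)$ put
\[
E_\gamma=\{(y,y'):\gamma\Pi(y)=\Pi'(y')\}.
\]
This is a definable analytic set of dimension at most one, so it contains open pieces of only finitely many algebraic curves. Every special curve has an open piece in some $E_\gamma$, for some pair of charts. It therefore suffices to show that the definable set of $\gamma$ with $E_\gamma$ infinite is finite.

Suppose not. Then this set is uncountable. For each of its elements there are discs $B,B'$, taken from a fixed countable basis, such that $\Pi'$ embeds $B'$ and $\gamma\Pi(B)\subset\Pi'(B')$. One pair of discs works for uncountably many $\gamma$, and hence, by definability, along a smooth arc in $\Sp_\mu(\C)$. Differentiating gives a non-zero element of $\mathfrak{sp}_\mu(\C)$ whose vector field is tangent to an open piece of $\Pi'(B')$.

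By analytic continuation, this vector field is tangent to the period curve along the whole universal cover of $S'$. The elements of $\mathfrak{sp}_\mu(\C)$ with this property form a subspace stable under monodromy, so all elements have it. This is absurd, because the compact dual is homogeneous of dimension greater than one.
\end{proof}

Fix non-constant rational functions $x$ on $S$ and $x'$ on $S'$.

\begin{lemma}\label{lem:mono}
Let $R$ be an irreducible polynomial of degree at most $\delta\ge2$. Let $\Gamma$ be a component of $R(x,x')=0$ which dominates both factors and is not special. For all but at most $\delta^C$ primes $\ell$, the monodromy of $\V\oplus\V'$ on $\widetilde\Gamma$ modulo $\ell$ is $\Sp_\mu(\F_\ell)^2$.
\end{lemma}

\begin{proof}
Remove from $R(x,x')=0$ the points where $x$ or $x'$ is infinite or ramified, and those where the derivative of $R$ in its second variable vanishes. What remains is smooth. Its intersection with a product of two charts is semialgebraic, defined by a bounded number of polynomials of degree at most $C\delta$. By the Milnor--Thom bound \cite{Mil}, it has at most $\delta^C$ connected components.

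Thus a dense Zariski open subset of $\widetilde\Gamma$ is covered by at most $\delta^C$ connected open sets on which both local systems are framed. Choose a spanning tree for this covering. It shows that the monodromy group is generated by pairs $(\gamma,\gamma')$ of products of at most $\delta^C$ transition matrices. Their entries are integers of size at most $\exp(\delta^C)$.

Consider the linear equations $B\Ad\gamma=(\Ad\gamma')B$ for a map $B:\End^-\to\End^-$, as $(\gamma,\gamma')$ runs through the generators. They have no non-zero rational solution, because $\Gamma$ is not special. So some maximal minor is a non-zero integer of size at most $\exp(\delta^C)$. For $\ell$ not dividing it, the two adjoint representations remain non-isomorphic modulo $\ell$.

The group $\Sp_\mu(\F_\ell)$ is generated by elements of order $\ell$, so it has no proper subgroup of index less than $\ell$. Since $\Gamma$ has degree at most $C\delta$ over $S$ and $S'$, the monodromy surjects onto each factor for $\ell>C\delta$. By Goursat's lemma, it is either the whole product or, modulo the centres, the graph of an automorphism of $\mathrm{PSp}_\mu(\F_\ell)$. Such an automorphism is induced by a similitude, which would make the adjoint representations isomorphic.
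\end{proof}

\part{Global relations}

\section{Relations on covers of prime level}\label{sec:relations}

There are finitely many types, so it suffices to prove Theorem~\ref{thm:main} for the points of one type. We fix a point $s_0\in\cB$ of that type. We enlarge $K$ so that $s_0\in S(K)$ and $\Gal(\Qb/K)$ acts trivially on $D_{s_0}$.

\subsection{Proximity to the centre}

Choose $x\in K(S)$ whose zeros are simple, lie in $S$, and include $s_0$. Fix a finite Galois stable set $\mathrm{Br}\subset\Qb^\times$ containing the finite branch values of $x$ and its finite values on the boundary of $S$. Put $\xi=x(s)$ and $H=h(\xi)$. Discarding finitely many points, we assume $\xi\notin\mathrm{Br}\cup\{0,\infty\}$.

Fix radii for the sheet of $x$ through $s_0$, depending only on $v|_\Q$. We say that $s$ is \emph{$v$-close} to $s_0$ if $\xi$ lies within the radius at $v$ and $s$ is the $v$-adic value of this sheet at $\xi$. Put $\lambda_v=\log(1/|\xi|_v)$ in that case, and $\lambda_v=0$ otherwise. This is a Weil local height for the divisor $s_0$. Hence, once $H$ is large,
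\begin{equation}\label{eq:total}
\int_\Omega\lambda_v\ge H/C .
\end{equation}
Since $h(s)\le C(H+1)$, our task is to show that $H\le d^C$.

\subsection{Positions}

For a large prime $\ell$, let $Y\to S_{\Qb}$ be the finite \'etale cover whose fibre at $y$ is the set of isometries $T_s/\ell\to T_y/\ell$. It is irreducible of degree $|\Sp_\mu(\F_\ell)|$. The identity is a point $P$ of $Y$ above $s$. Let $I_\ell$ be the fibre above $s_0$, and let $\overline Y$ be the smooth completion of $Y$.

Apply Lemma~\ref{lem:DR} to $x:\overline Y\to\mathbb P^1$. The sheets through the points of $I_\ell$ have radii of cost at most $\ell^C$, which we take to depend only on $v|_\Q$. The sheet through $P$ has radii of cost at most $CH+\ell^C$.

Suppose $s$ is $v$-close to $s_0$ and $\xi$ lies within the first of these radii. Then $P$ lies on the sheet through a unique point $\gamma_v\in I_\ell$, which we call the \emph{position} at $v$. The places at which the position is undefined contribute at most $\ell^C$ to \eqref{eq:total}.

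\subsection{The relations}

Choose a sign such that $D_s^\pm\neq0$. Choose $t\in D_s^\pm$ and $t_0\in D_{s_0}^\pm$ which are primitive elements of $\End(T_s)$ and $\End(T_{s_0})$, and define
\[
\varphi:I_\ell\to\F_\ell,\qquad \varphi(\gamma)=\tr(\gamma t\gamma^{-1}t_0).
\]
This is a non-zero matrix coefficient of a non-trivial irreducible representation, so it is a non-constant polynomial of degree two. By Lemma~\ref{lem:density},
\begin{equation}\label{eq:fibres}
\text{every fibre of $\varphi$ has density at most $C/\ell$ in $I_\ell$.}
\end{equation}

For $\tau\in\Gal(\Qb/\Q)$ we mark by a prime the objects attached to the conjugate data: $S'$, $s'=\tau s$, $s_0'$, $x'$, $\xi'$, $Y'$, $P'$, $I_\ell'$, $\gamma'_v$, and $\varphi'$, the last being defined by $t^\tau$ and $t_0^\tau$. They depend only on $\tau|_L$.

\begin{lemma}\label{lem:relations}
\begin{enumerate}
\item The value $\varphi(\gamma_v)$ depends only on the restriction of $v$ to $L$.
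\item If $\tau$ fixes $v$ and $\gamma_v$ is defined, then $|\xi'|_v=|\xi|_v$, the position $\gamma'_v$ is defined, and $\varphi'(\gamma_v')=\varphi(\gamma_v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By transport of structure, $\gamma'_{\tau v}=\tau\gamma_v\tau^{-1}$ and $\varphi'(\tau\gamma\tau^{-1})=\varphi(\gamma)$. For (1), take $\tau\in\Gal(\Qb/L)$. For (2), take $\tau v=v$.
\end{proof}

An element $\tau$ is a \emph{Frobenius lift} at a place $v$ above $p$ if it fixes $v$ and induces the $p$-th power map on the residue field. The relation in Lemma~\ref{lem:relations}(2) can be trivial when $(s,s')$ lies on a special curve. The next proposition supplies other relations in that case. It is here that we use $s\in\cB$.

\begin{prop}\label{prop:special}
Fix the restriction $\tau|_L$, and suppose that $(s,s')$ lies on a special curve $\Gamma$. There is an integer $N_0$, independent of $s$ and $\ell$, with the following property. Let $v$ run through the places above primes $p\nmid N_0\ell$ at which $\gamma_v$ is defined and some Frobenius lift restricts to $\tau|_L$. Then the positions $\gamma_v$ lie in a subset of $I_\ell$ of density at most $C/\ell$.
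\end{prop}

\begin{proof}
By Lemma~\ref{lem:finite}, there are finitely many possibilities for $\Gamma$ and for a point $y_0\in\widetilde\Gamma$ above $(s_0,s_0')$. Fix $\iota_{y_0}$ for each of them. Choose $N_0$ so that, away from $N_0$:
\begin{itemize}
\item the families extend to smooth projective families over smooth models of the curves, the centres extend to sections, and being close to the centre means having the same reduction;
\item each $\widetilde\Gamma$ has a smooth model, finite over the product of these models, and each of its points above the reduction of $(s_0,s_0')$ is the reduction of some $y_0$;
\item the multipliers of the $\iota_{y_0}$ are units.
\end{itemize}
Fix $y\in\widetilde\Gamma$ above $(s,s')$. At each of our places $y$ has the same reduction as some $y_0$, and it suffices to treat the places belonging to one $y_0$. Define
\[
\alpha(a)=\iota_y^{-1}a^\tau\iota_y\quad(a\in D_s),\qquad
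\alpha_0(a_0)=\iota_{y_0}^{-1}a_0^\tau\iota_{y_0}\quad(a_0\in D_{s_0}).
\]
These are homomorphisms into $\End(V_s)$ and $\End(V_{s_0})$. They preserve traces and $\dagger$, and they do not depend on $v$.

Let $v$ be one of our places, above $p$, and take $\tau$ to be a Frobenius lift at $v$. For every prime $q\ne p$, specialization to the common reduction of $X_s$ and $X_{s_0}$ gives an isometry
\[
\gamma_{v,q}:T_s\otimes\Z_q\to T_{s_0}\otimes\Z_q .
\]
The cover $Y$ extends to a finite \'etale cover at $v$, so $\gamma_{v,\ell}$ reduces to $\gamma_v$. Define $\gamma'_{v,q}$ in the same way. Then $\gamma'_{v,q}\tau=\tau\gamma_{v,q}$. Also $\gamma'_{v,q}\iota_y=\iota_{y_0}\gamma_{v,q}$ up to a scalar, because the isomorphism $\Ad\iota$ of lisse sheaves extends over the smooth model of $\widetilde\Gamma$. It follows that the similitude $\Phi_q=\iota_{y_0}^{-1}\tau$ of $V_{s_0}\otimes\Q_q$ satisfies
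\begin{equation}\label{eq:Phi}
\Phi_q\,\gamma_{v,q}a\gamma_{v,q}^{-1}\,\Phi_q^{-1}=\gamma_{v,q}\alpha(a)\gamma_{v,q}^{-1},\qquad
\Phi_qa_0\Phi_q^{-1}=\alpha_0(a_0).
\end{equation}
In particular $\gamma=\gamma_{v,\ell}$ solves the equations
\begin{equation}\label{eq:trace}
\tr\bigl(\gamma\alpha(a)\gamma^{-1}\alpha_0(a_0)\bigr)=\tr(\gamma a\gamma^{-1}a_0).
\end{equation}
If one of these is not an identity in $\gamma$, Lemma~\ref{lem:density} finishes the proof.

Suppose that all of them are identities. By the irreducibility of $\End^\pm$ we get $\alpha(a)\otimes\alpha_0(a_0)=a\otimes a_0$ for $a\in D_s^\pm$ and $a_0\in D_{s_0}^\pm$ of the same sign. So $\alpha$ and $\alpha_0$ act on these spaces by mutually inverse scalars. The scalars are $\pm1$, because the trace form is preserved. Thus $\alpha$ and $\alpha_0$ are sign automorphisms with the same signs.

We claim that $\gamma_{v,\ell}$ is not generic. Suppose it is. Then \eqref{eq:Phi} with $q=\ell$ shows that $\alpha$ and $\alpha_0$ are trivial. Moreover $\gamma_{v,\ell}D_s\gamma_{v,\ell}^{-1}$ and $D_{s_0}$ generate the full matrix algebra. This means that the trace pairing on words in the two algebras has rank $\mu^2$. The words are algebraic correspondences on the common reduction, so by \cite{KM} the same holds with any $q\ne p$ in place of $\ell$. By \eqref{eq:Phi}, every $\Phi_q$ is therefore a scalar.

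Let $m\in\Q^\times$ be the multiplier of $\iota_{y_0}$. The multiplier of $\Phi_q$ is $(mp^n)^{-1}$. So $mp^n$ is a square in $\Q_q$ for all $q\ne p$, and hence in $\Q$. This is impossible, since $m$ is a unit at $p$ and $n$ is odd. The claim follows, and Proposition~\ref{prop:generic} and Lemma~\ref{lem:density} complete the proof.
\end{proof}

\part{The height bound and its applications}

\section{The height bound}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We keep the notation of Section~\ref{sec:relations}. The proof ends as soon as we reach an inequality $H\le d^C$.

\textbf{Step 1: Choice of a conjugate.} At each finite place $v$ choose a Frobenius lift $\tau_v$, in such a way that $\tau_v|_L$ depends only on the restriction of $v$ to the Galois closure of $L$. At archimedean places put $\tau_v=1$. There are at most $Cd$ possibilities for $\tau_v|_L$. By \eqref{eq:total}, there is a set $\Omega_1$ of places of closeness on which $\tau_v|_L$ is constant and
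\begin{equation}\label{eq:class}
\int_{\Omega_1}\lambda_v\ge\frac{H}{Cd}.
\end{equation}
From now on, primed symbols refer to this conjugation.

\textbf{Step 2: A plane curve through $(\xi,\xi')$.} Choose a prime $\ell$ between $C'd^2$ and $2C'd^2$, with $C'$ a large constant. We apply Proposition~\ref{prop:hasse} with $k=2$ to the part of $\overline Y\times\overline Y'$ above $\A^2$, the map $(x,x')$, and the point $(P,P')$. Let $\mathcal C$ consist of the sheets through those $(\gamma,\gamma')\in I_\ell\times I'_\ell$ with $\varphi(\gamma)=\varphi'(\gamma')$. By \eqref{eq:fibres} we may take $\varepsilon=C\ell^{-1/2}$ and $\Theta=d^C$.

By Lemma~\ref{lem:relations}(2), the left side of \eqref{eq:hasse} is at least $H/(Cd)-d^C$. If $C'$ is large, \eqref{eq:hasse} therefore gives $H\le d^C$. We may thus assume that
\[
R(\xi,\xi')=0
\]
for an irreducible $R\in\Qb[z,w]$ of degree and height at most $\delta=d^C$. We may also assume that $R$ involves both variables, and that $\xi$ is not a root of the leading coefficient or of the discriminant of $R$ with respect to $w$. In each excluded case $H=h(\xi)=h(\xi')\le d^C$.

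\textbf{Step 3: The curve is special.} Consider the Puiseux roots of $R$ at $z=0$. There are at most $\delta$ of them, and each has the form $y=au^\kappa+\cdots$ with $a\ne0$, $u^e=z$ and $e\le\delta$. For each $e$ fix a root $\zeta$ of $\zeta^e=\xi$.

By Lemma~\ref{lem:Eis}, after discarding places which contribute at most $d^C$ to \eqref{eq:class}, all these series converge at $\zeta$, and those with $\kappa\le0$ satisfy $|y(\zeta)|_v>|\xi|_v$. At each remaining place $\xi'$ is the value at $\zeta$ of one of the series. Since $|\xi'|_v=|\xi|_v$, that series has $\kappa>0$. So there are one series $y$, with $y(0)=0$, and a set $\Omega_2\subset\Omega_1$ such that $\xi'=y(\zeta)$ at all $v\in\Omega_2$ and
\begin{equation}\label{eq:branch}
\int_{\Omega_2}\lambda_v\ge\frac{H}{Cd\delta}-d^C .
\end{equation}

Let $\psi,\psi'$ be the sheets of $x,x'$ through $s_0,s_0'$. Let $\Gamma_1\subset\overline S\times\overline S'\times\A^1$ be the Zariski closure of the formal curve
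\[
u\mapsto\bigl(\psi(u^e),\psi'(y(u)),u\bigr),
\]
and let $\Gamma$ be the corresponding component of $R(x,x')=0$ in $S\times S'$. This formal curve has radii of cost at most $d^C$. Unless $H\le d^C$, it converges at $\zeta$ at some place of $\Omega_2$, and so $(s,s',\zeta)\in\Gamma_1$.

Suppose that $\Gamma$ is not special. By Lemma~\ref{lem:mono}, there is a new prime $\ell$ with $C'd\delta\le\ell\le d^C$ modulo which the monodromy of $\widetilde\Gamma$ is $\Sp_\mu(\F_\ell)^2$. The same is true for $\Gamma_1$, whose degree over $\Gamma$ is at most $e<\ell$. Form $Y$ and $Y'$ with this prime. The reduced preimage $\cY$ of $\Gamma_1$ in $\overline Y\times\overline Y'\times\A^1$ is then irreducible, and $u:\cY\to\A^1$ is finite of degree between $|I_\ell|^2$ and $d^C$.

We check the hypotheses of Proposition~\ref{prop:hasse} with $k=1$. Each $(\gamma,\gamma')\in I_\ell\times I'_\ell$ defines a sheet of $u$ at $0$, obtained by substituting $u^e$ and $y(u)$ in the sheets through $\gamma$ and $\gamma'$. By Lemma~\ref{lem:Eis}, these sheets have radii of cost at most $d^C$. The map $u$ is \'etale at $(P,P',\zeta)$, because $\xi,\xi'\notin\mathrm{Br}$ and $\partial_wR(\xi,\xi')\ne0$. The sheet through this point is obtained in the same way, from the sheets through $P$ and $P'$ and the root of $R(\xi+z,\xi'+w)$ that vanishes at $z=0$. This last polynomial has height at most $d^C(H+1)$. So Lemma~\ref{lem:Eis} gives radii of cost at most $d^C(h(\zeta)+1)$.

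Let $\mathcal C$ consist of the sheets with $\varphi(\gamma)=\varphi'(\gamma')$, and take $\varepsilon=C/\ell$ and $\Theta=d^C$. We have $h(\zeta)=H/e$ and $\log(1/|\zeta|_v)=\lambda_v/e$ on $\Omega_2$. By Lemma~\ref{lem:relations}(2) and \eqref{eq:branch}, the proposition gives either $H\le d^C$ or
\[
\frac{H}{Cd\delta}\le\frac{CH}{\ell}+d^C .
\]
If $C'$ is large, the latter also gives $H\le d^C$. We may therefore assume that $\Gamma$ is special.

\textbf{Step 4: Conclusion.} Choose once more a prime $\ell$ between $C'd^2$ and $2C'd^2$. The field $L$ has at most $Cd$ places above $\infty$, $\ell$ and the primes dividing $N_0$. By Lemma~\ref{lem:relations}(1) and \eqref{eq:fibres}, the positions at these places have density at most $Cd/\ell$ in $I_\ell$. By Proposition~\ref{prop:special}, the positions at the other places of $\Omega_1$ have density at most $C/\ell$.

Apply Proposition~\ref{prop:hasse} with $k=1$ to the part of $\overline Y$ above $\A^1$, the map $x$, the point $P$, and the sheets through all these positions. Here $\varepsilon=Cd/\ell$ and $\Theta=d^C$. By \eqref{eq:class} we obtain either $H\le d^C$ or
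\[
\frac{H}{Cd}\le\frac{Cd}{\ell}\,H+d^C .
\]
For $C'$ large, this again gives $H\le d^C$.
\end{proof}

\section{Applications to unlikely intersections}\label{sec:app}

\subsection{An endomorphism estimate}

We use the following form of the Chebotarev theorem. Assume (Z), and let $L'/L$ be a Galois extension of number fields and $M\ge2$ an integer. Then every conjugacy class of $\Gal(L'/L)$ is the Frobenius class of an unramified prime of $L$, prime to $M$, of norm at most
\begin{equation}\label{eq:cheb}
C(\theta)\bigl(\log|M\disc L'|\bigr)^{C(\theta)} .
\end{equation}
This is the argument of Lagarias and Odlyzko \cite{LO} with $1/2$ replaced by $\theta$; see \cite{FSW}.

\begin{proof}[Proof of Theorem~\ref{thm:end}]
Let $Z$ be the centre of $D_s$. The idempotent in the definition of a separated point is a polynomial in a Galois element commuting with $D_s$, so it is central. To $\sigma\in G_L=\Gal(\Qb/L)$ attach a graph on the characters of $Z$, joining two characters when $\sigma$ has a common eigenvalue on their eigenspaces in $V_s\otimes\Qb_{\ell_0}$. Choose $\sigma$ whose graph is disconnected and, subject to this, has as few edges as possible.

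Let $\phi$ be the product, over the pairs of characters that are not joined, of the resultants of the characteristic polynomials on the two eigenspaces. It is a non-zero class function on $G_L$, given by a polynomial of bounded degree in the matrix entries. Every element at which $\phi\ne0$ has the same graph as $\sigma$.

\emph{Two small primes.} We use a device of Faltings \cite{Fal83}. The function $\phi$ is a linear form on the endomorphisms of a fixed direct sum of tensor powers of $V_s\otimes\Q_{\ell_0}$. Let $\mathcal M$ be the $\Z_{\ell_0}$-span of the image of $G_L$ in this representation. The map $G_L\to(\mathcal M/\ell_0\mathcal M)^\times$ cuts out an extension $L'/L$ of bounded degree. By Nakayama's lemma, any subset of $G_L$ that surjects onto $\Gal(L'/L)$ spans $\mathcal M$. So $\phi$ does not vanish identically on such a subset.

Spreading out $f$ shows that $X_s$ has good reduction away from an integer $M$ with $\log M\le Cd\,h(s)$. The extension $L'/K(s)$ has bounded degree and is unramified away from $\ell_0M$. Also $\log|\disc K(s)|\le(d\,h(s))^C$. Hence $\log|\disc L'|\le(d\,h(s))^C$. Applying \eqref{eq:cheb} twice, we find two primes of $L$ of norm at most $(d\,h(s))^C$, with different residue characteristics not dividing $\ell_0M$, whose geometric Frobenius elements satisfy $\phi\ne0$.

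\emph{A subalgebra of small discriminant.} Let $F$ be one of these Frobenius elements, of residue characteristic $p$. By \cite{KM}, the traces $\tr(zF^j)$ with $z\in Z$ are rational and independent of $q\ne p$. So the graph of $F$ can be computed in any $q$-adic realization, and it is stable under the action of $\Gal(\Qb/\Q)$ on the characters. The functions that are constant on its components therefore define a $\Q$-subalgebra $E\ne\Q$ of $Z$. It is stable under $\dagger$, which acts on characters by complex conjugation, and it is the same for both primes.

Let $\Delta$ be the product of the differences of all ordered pairs of distinct eigenvalues of $F$. It is a non-zero integer, and $|\Delta|\le(d\,h(s))^C$ by the Weil bounds. Let $\pi$ be a primitive idempotent of $E\otimes\Qb$. The resultant of the characteristic polynomials of $F$ on the image and the kernel of $\pi$ divides $\Delta^{\mu^2}$. So $\Delta^{\mu^2}\pi\in\Zb[F]$ in each $q$-adic realization with $q\ne p$.

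Put $\mathcal O=E\cap\End(T_s)$. Since $F$ preserves $T_s\otimes\Z_q$, the elements $\Delta^{\mu^2}\pi$ lie in $\mathcal O\otimes\Zb_q$. Comparing Gram determinants for the trace form, we see that $\disc\mathcal O$ divides $\Delta^{2\mu^3}\prod_\pi\operatorname{rank}\pi$ in $\Z_q$. The second prime takes care of $q=p$. Hence $|\disc\mathcal O|\le(d\,h(s))^C$.

The positive definite form $\tr(tt^\dagger)$ on $\mathcal O$ has determinant $|\disc\mathcal O|$ and is at least $1$ on non-zero elements. Minkowski's second theorem now gives the required non-scalar $t$.
\end{proof}

\subsection{Finiteness}

\begin{proof}[Proof of Theorem~\ref{thm:fin}]
Let $\mathcal U$ be the set of non-scalar semisimple endomorphisms $t$ of the complex symplectic space of dimension $\mu$ that satisfy $t^\dagger=\pm t$. We first show that the Lagrangians stable under a given $t\in\mathcal U$ have codimension at least two in the Lagrangian Grassmannian.

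If $t$ is self-adjoint, with eigenspaces of dimensions $2g_i$, the codimension is $\sum_{i<j}g_ig_j\ge g-1\ge2$. If $t$ is skew-adjoint and $t^2$ is not scalar, apply this to $t^2$. If $t^2$ is scalar, the eigenspaces of $t$ are two Lagrangians. A stable Lagrangian is then determined by its intersection with the first, so the codimension is at least $g(g+1)/2-g^2/4\ge2$.

Now let $s$ belong to our set. Theorem~\ref{thm:end} and \eqref{eq:bound} give a non-scalar integral $t\in D_s$ with $\tr(tt^\dagger)\le d^C$. Replacing $t$ by a fixed multiple of $t\pm t^\dagger$, we may assume $t\in\mathcal U$.

Each conjugate $\sigma s$ over $K$ carries the integral Hodge endomorphism $t^\sigma$, which has the same Hodge norm as $t$. By Liouville's inequality, a coordinate $z$ at a boundary point satisfies $\log(1/|z(\sigma s)|)\le Cd\,h(s)$. By \S\ref{sec:charts}, the matrix of $t^\sigma$ in any chart containing $\sigma s$ therefore has entries of size at most $d^C$. Some chart contains at least $d/C$ of the conjugates. For this chart consider the definable set
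\[
\mathcal Z=\{(t,y):t\in\mathcal U\text{ is real and preserves the Lagrangian }F^{(n+1)/2}_y\}.
\]

We apply the counting theorem of Habegger and Pila \cite[Cor.~7.2]{HP}. For each $\epsilon>0$ it gives $c_\epsilon$ with the following property. If the points of $\mathcal Z$ with $t$ integral of size at most $B$ have more than $c_\epsilon B^\epsilon$ distinct second coordinates, then $\mathcal Z$ contains a continuous path with semialgebraic first coordinate and non-constant second coordinate. If $d$ is large, such a path exists.

The first coordinate of the path lies in a complex algebraic set of dimension at most one. By the codimension estimate, the Lagrangians stable under some element of $\mathcal U$ in this set lie in a proper subvariety of the Grassmannian. So $F_y^{(n+1)/2}$ lies in this subvariety for uncountably many $y$, and hence along the whole universal cover of $S$. This contradicts the Zariski density of the monodromy. Therefore $d$ is bounded, and \eqref{eq:bound} and Northcott's theorem finish the proof.
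\end{proof}

\begin{remark}
For $n=1$ the estimates of \cite{MW} can replace Theorem~\ref{thm:end} in this argument. Then neither (Z) nor separation is needed. For $n\ge3$ we do not know how to treat the points that are not separated.
\end{remark}

\begin{proof}[Proof of Corollary~\ref{cor:gl2}]
Let $V_s$ be of $\mathrm{GL}_2$-type. Then $D_s\otimes\C$ contains $g\ge5$ orthogonal idempotents of rank two with sum $1$, so $s\in\cB$. Over $\Qb_{\ell_0}$ they split the fibre into $G_L$-stable symplectic planes, all with the same determinant character.

If these planes all had the same trace, their semisimplifications would be isomorphic. The fibre would then have at most two distinct Hodge--Tate weights. By the Hodge--Tate comparison theorem, this contradicts the hypothesis on the Hodge numbers.

So the traces of some $\sigma\in G_L$ on the planes are not all equal. Two planes on which $\sigma$ has the same determinant and different traces share no eigenvalue. Summing the projectors onto the planes with one given trace, we see that $s$ is separated. Theorem~\ref{thm:fin} now applies.
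\end{proof}

\end{document}
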